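\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\operatorname{\bf E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Polynomially Many Copies Suffice for Non-Interactive Simulation\\
and for Binary Games with Noisy Entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two parties share many independent copies of a correlated source and may not communicate. How many copies do they need in order to reproduce, up to error $\eps$, anything they could do with an unlimited supply? For a fixed finite classical source and $k$ outputs per party, the best previous bound was $\exp(\poly(k/\eps))$. We show that $O(k^2/\eps^2)$ copies suffice. A bound of $O(1/\eps^2)$ also holds for any fixed number of parties and outputs when the source has full support.

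We also treat noisy maximally entangled states. For nonlocal games with $s$ questions and binary answers, $s\cdot\poly(1/\eps)$ copies achieve the unlimited-copy value to within $\eps$. Earlier bounds were at least exponential in $1/\eps$.

As an application, we give a {\em deterministic} algorithm that computes an $\eps$-net of all distributions simulable from a fixed classical source. Its running time is exponential in $(k/\eps)^{O(\log(k/\eps))}$, where the previous bound was triply exponential.
\end{abstract}

\section{Introduction}

A \emph{classical source} is a distribution $P$ on a finite set $X\times Y$. In the \emph{non-interactive simulation} problem, $n$ independent pairs are drawn from $P$. Alice sees their first components and Bob sees their second components. Each of them then outputs an element of $[k]$, using private randomness but no communication. A distribution on $[k]\times[k]$ that arises in this way is \emph{simulable from $n$ copies} of $P$. The study of these distributions goes back to G\'acs and K\"orner \cite{GK73} and Witsenhausen \cite{Wit75}; see also \cite{KA16}.

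The difficulty is that $n$ is unbounded. To decide even approximately whether a target is simulable, one wants a number $n_0$ such that everything simulable from any number of copies is $\eps$-close to something simulable from $n_0$ copies. Ghazi, Kamath and Sudan \cite{GKS16} obtained $n_0=\exp(\poly(1/\eps))$ for $k=2$. De, Mossel and Neeman \cite{DMN18} handled every $k$, with a bound of Ackermann type that comes from the regularity lemma of \cite{DS14}. Ghazi, Kamath and Raghavendra \cite{GKR18} reduced this to $\exp(\poly(k/\eps))$. To our knowledge this has remained the best bound, and it has been open whether $n_0$ can be polynomial, even for $k=2$.

The same question arises for entangled provers. With perfect EPR pairs there is no computable bound on the number of copies needed to play a nonlocal game nearly optimally, because $\mathrm{MIP}^*=\mathrm{RE}$ \cite{JNVWY20}. Noise changes this. Yao \cite{Yao19} gave a doubly exponential bound for binary games played with noisy EPR pairs, and Qin and Yao \cite{QY21} gave a computable bound for all games and all noisy maximally entangled states. The best bound we know is that of Dong, Fu, Natarajan, Qin, Xu and Yao \cite{DFNQXY24}. It is polynomial in the number of questions, but exponential in $\poly(1/\eps)$ even for binary answers.

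\subsection{Our contributions.}

Our first result shows that $n_0$ is polynomial for every classical source. Below, $\rho$ is the \emph{maximal correlation} of the source: the largest correlation between a mean-zero, unit-variance function of Alice's symbol and such a function of Bob's symbol.

\begin{theorem}[Classical sources]\label{thm:classical}
Let $P$ have support size $w$ and maximal correlation $\rho<1$, and suppose that every symbol of $X$ and of $Y$ has probability at least $\alpha$. Every distribution on $[k]\times[k]$ that is simulable from some number of copies of $P$ is within total variation distance $\eps$ of one that is simulable from
\[
r=\left\lceil \frac{9k^2w}{\alpha^4(1-\rho)^2\eps^2}\right\rceil
\]
copies.
\end{theorem}

The case $\rho=1$ is trivial. There the parties share a nonconstant random variable \cite{Wit75}, and they can approximate any target from $O_P(\log(k/\eps))$ copies.

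Our second result concerns quantum sources. A \emph{noisy maximally entangled state} is a finite-dimensional bipartite state whose marginals are maximally mixed and whose maximal correlation \cite{Bei13} is less than $1$. An EPR pair subjected to any positive amount of depolarizing noise is an example.

\begin{theorem}[Noisy entanglement, informal statement]\label{thm:quantum-informal}
For every noisy maximally entangled state $\psi$ there is a constant $C$ with the following property. In every nonlocal game with $s$ questions and two answers per player, and for every $\eps\le 1/2$, the value attainable with $s\cdot\eps^{-C}$ copies of $\psi$ is within $\eps$ of the value attainable with unlimited copies.
\end{theorem}

Theorem~\ref{thm:classical} extends to more than two parties for sources of full support (Theorem~\ref{thm:multi}). It also gives a faster algorithm than exhaustive search with the earlier values of $n_0$, which takes triply exponential time.

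\begin{theorem}[Computing the simulable distributions]\label{thm:algorithm}
Fix a classical source with rational probabilities and $\rho<1$. There is a deterministic algorithm which, given $k\ge2$ and $\eps\le1/2$, runs in time $\exp\big((k/\eps)^{O(\log(k/\eps))}\big)$ and outputs a list of simulable distributions on $[k]\times[k]$. Every simulable distribution is within total variation distance $\eps$ of a member of the list.
\end{theorem}

\noindent{\bf Discussion.}
In Theorem~\ref{thm:classical} the exponents are absolute constants. In Theorem~\ref{thm:quantum-informal} the exponent depends on the state. Three matters are not settled here: quantum games with three or more answers, multi-party sources without full support, and lower bounds on the number of copies.

\subsection{Techniques.}

Our plan for quantum sources shares its head and tail outline with the work of De, Diakonikolas and Servedio \cite{DDS13} on deterministic counting for degree-$2$ polynomial threshold functions. They decouple a quadratic form by a spectral decomposition and set aside a short \emph{head} of dominant coordinates. A central limit theorem then lets them replace the entire \emph{tail} by a single Gaussian. The result is a junta on $\poly(1/\eps)$ variables with almost the same distribution, and the junta is analyzed directly. We decouple the source, keep a short head of copies intact, and replace the tail by something small.

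Earlier work on simulation also uses heads and tails, and it loses an exponential at a specific point. It smooths a strategy into a polynomial of degree $\poly(1/\eps)$ and applies an invariance principle \cite{MOO10} to that polynomial, at a cost exponential in the degree. Yet the correlations depend, up to $\eps$, only on the terms of degree $O(\log(1/\eps))$. One cannot simply truncate to that degree, since the truncation is no longer a valid strategy. We get around this in two ways.

First, we apply the head and tail argument to a \emph{dual witness}. If no valid strategy for a simpler source has the desired low-degree coefficients, then some polynomial of degree $O(\log(1/\eps))$ certifies this. We discard the head of that polynomial and apply a central limit theorem to its tail. This has only polynomial cost, and it shows that no such certificate exists. The outcome is that all but $s\cdot\poly(1/\eps)$ copies of a quantum source can be measured before the questions arrive.

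Second, we compress a classical tail without any reference to degree. The parties hash $n$ coordinates into $r$ buckets and use one real sample per bucket. This distorts the marginals by about $1/\sqrt r$, which would be fatal for a strategy such as majority. However, each party can repair its own marginal \emph{exactly}, and once the marginals are exact the remaining distortion is harmless. Classical sources need only this second step.

Several ingredients have precedents. Fixing a random dimension reduction by a variance bound is the approach of \cite{GKR18}, where it is applied to Gaussian polynomials. The duality between bounded functions and their low-degree coefficients is familiar from the Chow parameters problem \cite{TTV09,DDFS14}. Our central limit theorem is a Lindeberg argument in the manner of \cite{MOO10}, and operator versions of that argument appear in \cite{QY21,DFNQXY24}. A polynomial loss in the Majority is Stablest theorem on the cube was obtained, by a different method, in \cite{EMR23}.

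\subsection{Organization.}

Section~\ref{sec:main} proves Theorems~\ref{thm:classical} and~\ref{thm:quantum-informal}. Section~\ref{sec:multi} treats more than two parties, and Section~\ref{sec:alg} gives the algorithm. Standard facts are collected in Appendix~\ref{sec:background}.

\section{A junta theorem for two parties}\label{sec:main}

\subsection{Setting and intuition.}

We use one language for classical and quantum sources. A \emph{register} is a finite-dimensional $C^*$-algebra with a faithful tracial state, written $\tr$; thus $\tr 1=1$. The two examples to keep in mind are functions on a finite set with $\tr=\E$, and matrices with the normalized trace. We write $\|A\|_p=(\tr|A|^p)^{1/p}$, and $\|A\|_\infty$ for the operator norm. The Hermitian elements form a real Hilbert space under $\langle A,B\rangle=\tr(AB)$.

\begin{definition}
A \emph{source} is a state $\psi$ on a product $\cA\otimes\cB$ of registers whose two marginals are the traces. Its \emph{maximal correlation} is the maximum of $|\psi(A\otimes B)|$ over Hermitian $A,B$ with trace zero and $\|A\|_2,\|B\|_2\le1$.

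A \emph{strategy} with $s$ questions and $k$ answers gives Alice, for each $j\in[s]$, positive semidefinite elements $A^j_1,\dots,A^j_k$ of $\cA$ that sum to $1$, and similarly gives Bob elements $B^{j'}_d$ of $\cB$. Its \emph{output} on the questions $(j,j')$ is the distribution $(c,d)\mapsto\psi(A^j_c\otimes B^{j'}_d)$.
\end{definition}

Classical sources and noisy maximally entangled states are both sources in this sense. Non-interactive simulation is the case of one question and the source $P^{\otimes n}$.

Given a strategy for $\psi^{\otimes n}$, the first stage (Section~\ref{sec:first}) finds a small set $H\subseteq[n]$ and replaces each copy outside $H$ by a sample from a classical source $P$. Such a sample can be obtained by measuring a constant number of copies of $\psi$. The second stage (Section~\ref{sec:second}) reduces the number of classical samples to $O(1/\eps^2)$ and leaves the copies in $H$ untouched.

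\subsection{A central limit theorem for the trace norm.}\label{sec:clt}

An \emph{ensemble} is a list $\chi_0=1,\chi_1,\dots,\chi_M$ of orthonormal Hermitian elements of a register. For $L\ge4$, it is \emph{$L$-bounded} if $\sum_{\mu\ge1}\|\chi_\mu\|_\infty^2\le L/4$. Given an ensemble $\chi^{(i)}$ at each site $i\in[n]$, a \emph{polynomial} is an element
\[
q=\sum_\kappa \widehat q(\kappa)\,\chi^{(1)}_{\kappa_1}\otimes\cdots\otimes\chi^{(n)}_{\kappa_n}
\]
with real coefficients. The degree of a term is $|\kappa|=\#\{i:\kappa_i\ne0\}$, and $q^{\le D}$ is the sum of the terms of degree at most $D$. The \emph{influence} of site $i$ is $\Inf_i(q)=\sum_{\kappa_i\ne0}\widehat q(\kappa)^2$. If $q$ has degree at most $D$, then $\sum_i\Inf_i(q)\le D\|q\|_2^2$.

We need the following version of Bonami's lemma, which has the usual proof.

\begin{lemma}\label{lem:bonami}
A polynomial $q$ of degree at most $D$ in $L$-bounded ensembles satisfies $\|q\|_4\le L^{D/2}\|q\|_2$.
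\end{lemma}

\begin{proof}
Split off the first site: $q=1\otimes q_0+\Delta$, where $\Delta=\sum_{\mu\ge1}\chi_\mu\otimes q_\mu$. Put $a=\|q_0\|_4$ and $b=\|\Delta\|_4$. In the expansion of $\tr q^4$, the terms with exactly one factor $\Delta$ vanish. H\"older's inequality bounds the others, giving
\[
\|q\|_4^4\le a^4+6a^2b^2+4ab^3+b^4\le(a^2+4b^2)^2 .
\]
The triangle and Cauchy--Schwarz inequalities give $b^2\le(L/4)\sum_{\mu\ge1}\|q_\mu\|_4^2$. Hence $\|q\|_4^2\le\|q_0\|_4^2+L\sum_{\mu\ge1}\|q_\mu\|_4^2$. By induction on $n$, $\|q\|_4^2\le\sum_\kappa L^{|\kappa|}\widehat q(\kappa)^2$.
\end{proof}

\begin{lemma}\label{lem:clt}
Let $D\ge1$ and $\delta>0$, and put $\beta=\delta^6/(36D^2L^{3D})$. Let $q$ have degree at most $D$ and $\|q\|_2\le1$. Suppose that $\Inf_i(q)\le\beta$ for all $i$ in a set $T$. Obtain $\tilde q$ from $q$ by replacing the ensemble at each site of $T$ with another of the same length, possibly in a different register. If all the ensembles are $L$-bounded, then
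\[
\big|\|q\|_1-\|\tilde q\|_1\big|\le 2\delta/3 .
\]
\end{lemma}

\begin{proof}
Fix $t>0$, and replace the ensembles one site at a time. Just before the step at site $i$, write the current polynomial as $R+\Delta$, where $R=1\otimes R_0$ does not involve site $i$ and $\Delta=\sum_{\mu\ge1}\chi_\mu\otimes R_\mu$. Let
\[
\Theta(v)=\tr\exp\big(\sqrt{-1}\,t(R+v\Delta)\big).
\]
By Fact~\ref{fact:duhamel}, the numbers $\Theta(0)$, $\Theta'(0)$ and $\Theta''(0)$ depend on the ensemble at site $i$ only through $\tr\chi_\mu$ and $\tr(\chi_\mu\chi_\nu)$. They are therefore the same before and after the replacement. The same fact and Lemma~\ref{lem:bonami} give, for either ensemble,
\[
|\Theta'''(v)|\le t^3\|\Delta\|_3^3\le t^3\|\Delta\|_4^3\le t^3L^{3D/2}\,\Inf_i(q)^{3/2}.
\]
Apply Taylor's theorem to both ensembles and sum over $i\in T$. Since $\sum_{i\in T}\Inf_i(q)^{3/2}\le D\sqrt\beta$, we get
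\[
\big|\tr\cos(tq)-\tr\cos(t\tilde q)\big|\le\frac{t^3}{3}L^{3D/2}D\sqrt\beta=\frac{t^3\delta^3}{18}.
\]
The left side is also at most $2$. Now use $|x|=\frac2\pi\int_0^\infty(1-\cos tx)\,t^{-2}\,dt$, splitting the integral at $U=4/\delta$:
\[
\big|\|q\|_1-\|\tilde q\|_1\big|\le\frac2\pi\left(\frac{U^2\delta^3}{36}+\frac2U\right)=\frac{17\delta}{9\pi}\le\frac{2\delta}3 .\qedhere
\]
\end{proof}

\subsection{The first stage: Making the tail classical.}\label{sec:first}

Fix a source $\psi$ on $\cA\otimes\cB$ with maximal correlation $\rho<1$. This stage proves the following.

\begin{theorem}\label{thm:first}
There are a constant $C$ and a classical source $P$, both depending only on $\psi$, with these properties.
\begin{itemize}
\item[(a)] $P$ has maximal correlation at most $\rho$, and a sample of $P$ is obtained by local measurements on at most $C$ copies of $\psi$.
\item[(b)] For every $\eps\le1/2$ and every strategy for $\psi^{\otimes n}$ with $s$ questions and two answers, there are a partition $[n]=H\cup T$ with $|H|\le s\,\eps^{-C}$ and a strategy for $\psi^{\otimes H}\otimes P^{\otimes T}$. On every pair of questions, the outputs of the two strategies are within total variation distance $\eps$.
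\end{itemize}
\end{theorem}

\subsubsection{Decoupling the source.}

Take a singular value decomposition of the bilinear form $\psi(A\otimes B)$ on the Hermitian elements of trace zero. It gives orthonormal Hermitian bases $\sigma_0=1,\sigma_1,\dots,\sigma_m$ of $\cA$ and $\sigma'_0=1,\sigma'_1,\dots,\sigma'_{m'}$ of $\cB$ such that
\begin{equation}\label{eq:svd}
\psi(\sigma_\mu\otimes\sigma'_\nu)=0\qquad\text{whenever }\mu\ne\nu .
\end{equation}

The source $P$ is defined from $\max(m,m')$ copies of $\psi$. For $1\le\mu\le m$, Alice measures the observable $\sigma_\mu$ on copy $\mu$ and records the eigenvalue $z_\mu$. For $1\le\nu\le m'$, Bob measures $\sigma'_\nu$ on copy $\nu$ and records $z'_\nu$. Let $P$ be the joint distribution of the two records, and put $z_0=z'_0=1$.

A function of Alice's record is a Hermitian element of her copies with the same mean and the same $2$-norm, and likewise for Bob. So $P$ has maximal correlation at most $\rho$ by Fact~\ref{fact:levels}, which proves part (a). Different copies are independent, so (\ref{eq:svd}) gives
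\begin{equation}\label{eq:match}
\E[z_\mu z'_\nu]=\psi(\sigma_\mu\otimes\sigma'_\nu)\qquad\text{for all }0\le\mu\le m,\ 0\le\nu\le m'.
\end{equation}

Let $\cZ$ be the register of functions of Alice's record. The elements $z_0,\dots,z_m$ are orthonormal. Extend them to an orthonormal basis $z_0,\dots,z_M$ of $\cZ$. We also use a third ensemble, of the same length as this basis:
\begin{equation}\label{eq:padded}
\sigma_0,\sigma_1,\dots,\sigma_m,\ \xi_{m+1},\dots,\xi_M .
\end{equation}
Here the $\xi_\mu$ are independent uniform signs, and the register is the product of $\cA$ with the functions of these signs. Choose $L$, depending only on $\psi$, so that these three ensembles and their counterparts for Bob are $L$-bounded.

Given a partition $[n]=H\cup T$, let $\iota$ map the Hermitian elements of $\cA^{\otimes n}$ to those of $\cA^{\otimes H}\otimes\cZ^{\otimes T}$ by substituting $z_\mu$ for $\sigma_\mu$ at every site of $T$. Define $\iota'$ similarly for Bob. These maps preserve degrees and $2$-norms. Writing $\Psi=\psi^{\otimes H}\otimes P^{\otimes T}$, equation (\ref{eq:match}) gives
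\begin{equation}\label{eq:iota}
\Psi(\iota A\otimes\iota'B)=\psi^{\otimes n}(A\otimes B).
\end{equation}

\subsubsection{Restoring boundedness.}

The map $\iota$ preserves correlations, but it can increase the operator norm. The next proposition repairs this while changing the low-degree part very little.

\begin{proposition}\label{prop:transfer}
Let $D,\delta,\beta$ be as in Lemma~\ref{lem:clt}, and put $\tau=\beta\delta^2/(9D)$. Let $A\in\cA^{\otimes n}$ be Hermitian, with $\|A\|_\infty\le1$ and $\Inf_i(A^{\le D})\le\tau$ for all $i\in T$. Then there is a Hermitian $F\in\cA^{\otimes H}\otimes\cZ^{\otimes T}$ with
\[
\|F\|_\infty\le1\qquad\text{and}\qquad\|F^{\le D}-\iota A^{\le D}\|_2\le\delta .
\]
\end{proposition}

\begin{proof}
The set $\mathcal K=\{F^{\le D}:F\text{ Hermitian},\ \|F\|_\infty\le1\}$ is compact and convex. For $q$ of degree at most $D$, the maximum of $\langle\cdot,q\rangle$ over $\mathcal K$ is $\|q\|_1$. By Fact~\ref{fact:distance}, it suffices to prove that
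\begin{equation}\label{eq:dual}
\langle\iota A^{\le D},q\rangle\le\|q\|_1+\delta
\end{equation}
for every polynomial $q$ in $\cA^{\otimes H}\otimes\cZ^{\otimes T}$ with degree at most $D$ and $\|q\|_2\le1$.

Fix such a $q$. Its head is the set $J=\{i\in T:\Inf_i(q)>\beta\}$, which has size at most $D/\beta$. Let $q'$ be the sum of the terms of $q$ that involve no site of $J$. The terms of $\iota A^{\le D}$ that do involve $J$ have total squared weight at most $|J|\tau$. Hence
\begin{equation}\label{eq:head}
|\langle\iota A^{\le D},q-q'\rangle|\le\sqrt{|J|\tau}\le\delta/3 .
\end{equation}
The element $\mathrm{sign}(q')$ involves no site of $J$, so it is orthogonal to $q-q'$. Therefore
\begin{equation}\label{eq:contract}
\|q'\|_1=\langle\mathrm{sign}(q'),q\rangle\le\|q\|_1 .
\end{equation}

Every site of $T$ has influence at most $\beta$ on $q'$. Obtain $\tilde q$ from $q'$ by substituting the ensemble (\ref{eq:padded}) for $z_0,\dots,z_M$ at each site of $T$. Regard $A$ as an element of the same register as $\tilde q$, constant in the signs. Comparing coefficients, and then applying H\"older's inequality and Lemma~\ref{lem:clt}, we get
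\[
\langle\iota A^{\le D},q'\rangle=\langle A,\tilde q\rangle\le\|\tilde q\|_1\le\|q'\|_1+2\delta/3 .
\]
Together with (\ref{eq:head}) and (\ref{eq:contract}), this proves (\ref{eq:dual}).
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:first}(b).}

A measurement with two answers has the form $\{(1\pm A)/2\}$ for a Hermitian $A$ with $\|A\|_\infty\le1$. So the given strategy consists of $2s$ such observables. Set
\[
\delta=\eps/3,\qquad D=\left\lceil\frac{\ln(1/\delta)}{1-\rho}\right\rceil ,
\]
so that $\rho^D\le\delta$. Let $\tau$ be as in Proposition~\ref{prop:transfer}. Let $H$ be the set of sites whose influence exceeds $\tau$ on the degree-$\le D$ part of at least one of the observables. Then
\[
|H|\le\frac{2sD}{\tau}=\frac{648\,s\,D^4L^{3D}}{\delta^8}\le s\,\eps^{-C}
\]
for a constant $C$ depending only on $\psi$.

Apply Proposition~\ref{prop:transfer} to each observable. Suppose that Alice's $A$ becomes $F$ and Bob's $B$ becomes $G$. Then $|\tr F-\tr A|\le\delta$ and $|\tr G-\tr B|\le\delta$.

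By Fact~\ref{fact:levels}, truncating both observables to degree $D$ changes each of $\Psi(F\otimes G)$ and $\psi^{\otimes n}(A\otimes B)$ by at most $\delta$. By (\ref{eq:iota}) and Proposition~\ref{prop:transfer}, the two truncated correlations differ by at most $2\delta$. Hence
\[
|\Psi(F\otimes G)-\psi^{\otimes n}(A\otimes B)|\le4\delta .
\]
The new probability of the answers $(c,d)\in\{-1,1\}^2$ is $\frac14\big(1+c\tr F+d\tr G+cd\,\Psi(F\otimes G)\big)$, and the old probability has the same form. The two outputs are therefore within total variation distance $(\delta+\delta+4\delta)/2=\eps$. \qed

\subsection{The second stage: Compressing a classical tail.}\label{sec:second}

Let $P$ be a classical source with parameters $w,\alpha,\rho$ as in Theorem~\ref{thm:classical}. Let $\varphi$ be any other source, possibly trivial, which this stage leaves intact. A measurement of Alice for $\varphi\otimes P^{\otimes n}$ is a function $f=(f_1,\dots,f_k)$ that assigns to each $x\in X^n$ a measurement on her register of $\varphi$. We write $g$ for a measurement of Bob.

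The following procedure simulates $n$ samples from $r$ samples. Both parties use the same map $h$, which will be fixed in advance.

\medskip
\noindent\framebox{\begin{minipage}{0.97\textwidth}
{\tt Expand}$_h$ \quad (Alice's side; Bob's is symmetric)

\smallskip
{\bf Input:} A string $a\in X^r$. The parameter is a map $h:[n]\to[r]$.\\
{\bf Output:} A random string $x\in X^n$.
\begin{enumerate}
\item Let $\widehat p$ be the empirical distribution of the symbols of $a$, and let $P_X$ be Alice's marginal. Let $\theta_a\ge0$ be the least number with $(1-\theta_a)\widehat p\le P_X$ pointwise. Choose a distribution $\nu_a$ with
\[
P_X=(1-\theta_a)\,\widehat p+\theta_a\,\nu_a .
\]
\item Independently for each $i\in[n]$, set $x_i=a_{h(i)}$ with probability $1-\theta_a$, and otherwise draw $x_i$ from $\nu_a$.
\end{enumerate}
\end{minipage}}
\medskip

Let $f_h(a)$ be the average of $f(x)$ over the output $x$ of {\tt Expand}$_h(a)$, and define $g_h$ in the same way. These are measurements for $\varphi\otimes P^{\otimes r}$.

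\begin{theorem}\label{thm:second}
Let $r\ge2$, and let $h:[n]\to[r]$ be uniformly random. The expected total variation distance between the output of $(f,g)$ and the output of $(f_h,g_h)$ is at most
\[
\frac{3k}{\alpha^2(1-\rho)}\sqrt{\frac wr}.
\]
\end{theorem}

The proof rests on two lemmas. The first says that a change in the source which preserves the marginals has an effect that does not grow with $n$. We write $\|Q-P\|_1$ for the sum of the absolute differences of the probabilities.

\begin{lemma}\label{lem:stable}
Let $Q$ be a distribution on $X\times Y$ with the same marginals as $P$. For all $n$, and all Hermitian $A$ and $B$ in the respective registers,
\[
\big|(\varphi\otimes Q^{\otimes n})(A\otimes B)-(\varphi\otimes P^{\otimes n})(A\otimes B)\big|
\le\frac{\|Q-P\|_1}{\alpha(1-\rho)}\,\|A\|_2\|B\|_2 .
\]
\end{lemma}

\begin{proof}
Let $S_P$ and $S_Q$ be the operators that represent the forms $\E_P[uv]$ and $\E_Q[uv]$ on mean-zero functions. Because the marginals agree, they act between the same two Hilbert spaces. We have $\|S_P\|=\rho$ and $\|S_Q\|\le1$. A function of unit norm is bounded by $\alpha^{-1/2}$, so
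\[
\eta:=\|S_Q-S_P\|\le\|Q-P\|_1/\alpha .
\]
By Fact~\ref{fact:levels}, the form $Q^{\otimes n}-P^{\otimes n}$ is block diagonal, with one block for each set of sites. The block for the empty set is zero. The block for a set of $\ell\ge1$ sites is
\[
S_Q^{\otimes\ell}-S_P^{\otimes\ell}=\sum_{j=0}^{\ell-1}S_P^{\otimes j}\otimes(S_Q-S_P)\otimes S_Q^{\otimes(\ell-1-j)},
\]
which has norm at most $\eta/(1-\rho)$. The form $\varphi$ has norm at most $1$, so tensoring with it does not increase the norm.
\end{proof}

The second lemma says that the choice of $h$ hardly matters. For a string $\omega$ of length $r$, write $\omega\circ h=(\omega_{h(1)},\dots,\omega_{h(n)})$.

\begin{lemma}\label{lem:variance}
Let $\omega$ consist of $r\ge2$ i.i.d.\ symbols from an alphabet of size $w$, and let $h\in[r]^n$ be uniform and independent of $\omega$. Let $W(\omega,h)$ be a real function that, for each fixed $\omega$, depends on $h$ only through $\omega\circ h$. Then
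\[
\Var_h\big[\E_\omega W\big]\le\frac{w-1}{r-1}\,\E[W^2].
\]
\end{lemma}

\begin{proof}
Give $[r]$ the uniform measure. Let $\Pi_\omega$ be the orthogonal projection of $L^2([r])$ onto the functions of $\omega_j$, where $j\in[r]$ is the variable. Let $\Pi^\circ_\omega$ be its restriction to mean-zero functions, which is a projection of rank at most $w-1$.

The operator $\E_\omega\Pi^\circ_\omega$ commutes with all permutations of $[r]$, so it equals $\lambda I$ on the mean-zero functions for some $\lambda$. Taking traces shows that $\lambda\le(w-1)/(r-1)$.

Let $u\in L^2([r]^n)$ have mean zero, and let $u=\sum_{S\ne\emptyset}u_S$ be its decomposition by sets of sites (Fact~\ref{fact:levels}). The projection $\Pi_\omega^{\otimes n}$ preserves each summand of this decomposition. On $u_S$ it acts as $\Pi^\circ_\omega$ at every site of $S$. Omitting all but one of these factors can only increase the norm, so $\E_\omega\|\Pi_\omega^{\otimes n}u_S\|_2^2\le\lambda\|u_S\|_2^2$. Summing over $S$ gives
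\[
\E_\omega\|\Pi_\omega^{\otimes n}u\|_2^2\le\lambda\|u\|_2^2 .
\]

Take $u=\E_\omega W-\E W$. By assumption, $\Pi_\omega^{\otimes n}$ fixes $W(\omega,\cdot)$. Therefore
\[
\|u\|_2^2=\E_\omega\langle u,W(\omega,\cdot)\rangle
=\E_\omega\langle\Pi_\omega^{\otimes n}u,W(\omega,\cdot)\rangle
\le\sqrt\lambda\,\|u\|_2\,\E[W^2]^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
Let $\omega=(a,b)\sim P^{\otimes r}$, and for $c,d\in[k]$ put
\[
W_{cd}(\omega,h)=\varphi\big(f_{h,c}(a)\otimes g_{h,d}(b)\big).
\]
These numbers are nonnegative and sum to $1$. The output of $(f_h,g_h)$ is $\E_\omega W$. We compare it first with $\E W$, and then compare $\E W$ with the output of $(f,g)$.

\smallskip\noindent{\bf Fluctuation in $h$.}
For fixed $\omega$, each $W_{cd}$ depends on $h$ only through $\omega\circ h$. By Lemma~\ref{lem:variance} and Cauchy--Schwarz,
\begin{equation}\label{eq:fluct}
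\E_h\sum_{c,d}\big|\E_\omega W_{cd}-\E W_{cd}\big|
\le\sqrt{\frac{2w}r}\sum_{c,d}\E[W_{cd}^2]^{1/2}\le k\sqrt{\frac{2w}r}.
\end{equation}

\smallskip\noindent{\bf Bias.}
Fix $\omega$ and let $h$ be random. The pairs $(x_i,y_i)$ produced by the two parties are then i.i.d. Call their common distribution $Q_\omega$. By Step~1 of {\tt Expand}, \emph{the marginals of $Q_\omega$ are exactly those of $P$}.

Let $\widehat P$ be the empirical distribution of $\omega$, and put $e=\|\widehat P-P\|_1$. We have
\[
\theta_a=\max_{x:\,\widehat p(x)\ge P_X(x)}\frac{\widehat p(x)-P_X(x)}{\widehat p(x)}\le\frac e{2\alpha},
\]
and the same bound holds for $\theta_b$. A pair drawn from $Q_\omega$ is a pair drawn from $\widehat P$ that is then altered with probability at most $\theta_a+\theta_b$. Hence
\[
\|Q_\omega-P\|_1\le e+2(\theta_a+\theta_b)\le3e/\alpha .
\]

Now $\E_hW_{cd}(\omega,h)=(\varphi\otimes Q_\omega^{\otimes n})(f_c\otimes g_d)$. Since $0\le f_c\le1$, we have $\sum_c\|f_c\|_2^2\le\sum_c\tr f_c=1$. Thus $\sum_c\|f_c\|_2\le\sqrt k$, and similarly for $g$. Lemma~\ref{lem:stable} and the bound $\E e\le\sqrt{w/r}$ (Fact~\ref{fact:empirical}) give
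\begin{equation}\label{eq:bias}
\sum_{c,d}\big|\E W_{cd}-(\varphi\otimes P^{\otimes n})(f_c\otimes g_d)\big|
\le\frac{3k}{\alpha^2(1-\rho)}\sqrt{\frac wr}.
\end{equation}
The expected total variation distance is at most half the sum of (\ref{eq:fluct}) and (\ref{eq:bias}), which proves the theorem.
\end{proof}

\subsection{Putting it all together.}

For Theorem~\ref{thm:classical}, apply Theorem~\ref{thm:second} with $\varphi$ trivial. With the stated value of $r$, the expected distance is at most $\eps$. Some fixed $h$ therefore achieves distance at most $\eps$. Because $h$ is fixed, the new strategy uses no shared randomness. \qed

\begin{remark}
Private randomness can be removed as well. Suppose that both marginals are nonconstant. Each party can then use its own block of $O(\alpha^{-1}\log(k/\eps))$ further samples to draw its answer, at an additional error of $\eps$.
\end{remark}

The formal version of Theorem~\ref{thm:quantum-informal} is as follows.

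\begin{theorem}\label{thm:quantum}
For every source $\psi$ with maximal correlation less than $1$ there is a constant $C$ such that the following holds. Let $\eps\le1/2$, and let $\pi$ be a distribution on $[s]\times[s]$. For every $n$ and every strategy for $\psi^{\otimes n}$ with $s$ questions and two answers, there is a strategy that uses at most $s\,\eps^{-C}$ copies of $\psi$, such that the total variation distance between the two outputs is at most $\eps$ on average over questions drawn from $\pi$.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:first}, with error $\eps/2$, gives a strategy for $\psi^{\otimes H}\otimes P^{\otimes T}$ with $|H|\le s\,\eps^{-O_\psi(1)}$. Apply Theorem~\ref{thm:second} with $\varphi=\psi^{\otimes H}$ and $r=O_\psi(1/\eps^2)$, using the same random $h$ for all questions. The expected error is at most $\eps/2$ for each pair of questions. So some fixed $h$ has average error at most $\eps/2$ under $\pi$. Finally, the parties produce the $r$ samples of $P$ by measuring $O_\psi(r)$ further copies of $\psi$.
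\end{proof}

If $\pi$ is the question distribution of a game, the winning probability changes by at most $\eps$. This gives Theorem~\ref{thm:quantum-informal}.

\section{More than two parties}\label{sec:multi}

Now let $P$ be a distribution on $X_1\times\cdots\times X_p$, where party $j$ sees coordinate $j$ and outputs an element of $[k]$.

\begin{theorem}\label{thm:multi}
Suppose that every point of $X_1\times\cdots\times X_p$ has positive probability under $P$. Every distribution on $[k]^p$ that is simulable from some number of copies of $P$ is within total variation distance $\eps$ of one that is simulable from $O_{P,k}(1/\eps^2)$ copies.
\end{theorem}

Lemma~\ref{lem:variance} does not refer to the number of parties, so we only need a substitute for Lemma~\ref{lem:stable}. Let $\alpha$ now denote the least probability of a point.

\begin{lemma}\label{lem:multi}
If $Q$ has the same $p$ marginals as $P$, then for all $n$ and all $f_j:X_j^n\to[0,1]$,
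\[
\Big|\E_{Q^{\otimes n}}\prod_jf_j-\E_{P^{\otimes n}}\prod_jf_j\Big|\le\frac{40\,p^2\,2^p}{\alpha^2}\,\|Q-P\|_1 .
\]
\end{lemma}

\begin{proof}
We may assume that $\|Q-P\|_1\le\alpha/2$, since otherwise the right side exceeds $1$. Put $\gamma=\alpha/(20p)$. Let $E_j$ be the operator on signed measures that resamples coordinate $j$ from its marginal under $P$, and let $N=\prod_j\big((1-\gamma)I+\gamma E_j\big)$. Then
\[
N^{-1}=\prod_j\Big(I+\frac{\gamma}{1-\gamma}(I-E_j)\Big),
\qquad
\|N^{-1}-I\|_{1\to1}\le\Big(1+\frac{\alpha}{9p}\Big)^p-1\le\frac\alpha8 .
\]
Every point has probability at least $\alpha/2$ under both $P$ and $Q$. It follows that $P'=N^{-1}P$ and $Q'=N^{-1}Q$ are probability distributions. They have the same marginals as $P$, and $\|Q'-P'\|_1\le2\|Q-P\|_1$.

Let $g_j$ be the average of $f_j$ when each of its $n$ inputs is independently resampled with probability $\gamma$. Then
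\[
\E_{P^{\otimes n}}\prod_jf_j=\E_{P'^{\otimes n}}\prod_jg_j ,
\]
and the same identity holds for $Q$ and $Q'$. Resampling multiplies terms of degree $\ell$ by $(1-\gamma)^\ell$, so
\[
\sum_i\Inf_i(g_j)\le\max_\ell\,\ell(1-\gamma)^{2\ell}\le1/\gamma .
\]

Replace $P'$ by $Q'$ one site at a time. At site $i$, fix all the other sites and write $g_j=c_j+u_j$, where $c_j\in[0,1]$ is constant and $u_j$ is a mean-zero function on $X_j$ with $|u_j|\le1$. Expand $\prod_j(c_j+u_j)$. A term with at most one factor $u_j$ has the same mean under $P'$ and $Q'$. Each remaining term is bounded in absolute value by $\sum_j\|u_j\|_\infty^2\le\alpha^{-1}\sum_j\E u_j^2$.

In every hybrid, each party's symbols are i.i.d.\ from its marginal. So the average of $\E u_j^2$ over the other sites is $\Inf_i(g_j)$. Summing over $i$, the total change is at most $2\|Q-P\|_1\cdot2^p\cdot p/(\alpha\gamma)$.
\end{proof}

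\begin{proof}[Proof of Theorem~\ref{thm:multi}]
Each party runs {\tt Expand}$_h$, and we follow the proof of Theorem~\ref{thm:second} with $w=\prod_j|X_j|$. For each of the $k^p$ outcomes, Lemma~\ref{lem:variance} bounds the expected fluctuation in $h$ by $\sqrt{2w/r}$. The distribution $Q_\omega$ again has the correct marginals, and now $\|Q_\omega-P\|_1\le(1+p/\alpha)e$. By Lemma~\ref{lem:multi} and Fact~\ref{fact:empirical}, the bias of each outcome is $O_P(1/\sqrt r)$. Take $r=O_{P,k}(1/\eps^2)$ and fix a good $h$.
\end{proof}

\section{A deterministic algorithm for non-interactive simulation}\label{sec:alg}

Exhaustive search over strategies on $r$ copies takes time doubly exponential in $r$. We do better by searching only over their low-degree parts.

\subsection{Proof of Theorem~\ref{thm:algorithm}.}

Let $r=O(k^2/\eps^2)$ be given by Theorem~\ref{thm:classical} for error $\eps/2$. Put $\delta=\eps/(4k^2)$, and choose $D=O(\log(k/\eps))$ with $\rho^D\le\delta$.

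A strategy of Alice is a tuple of nonnegative functions $f_1,\dots,f_k$ on $X^r$ that sum to $1$. Its \emph{profile} is the vector of the numbers
\[
\E\big[f_c(x)\,\mathbf 1\{x_S=z\}\big],\qquad c\in[k],\quad S\subseteq[r],\quad|S|\le D,\quad z\in X^S .
\]
There are $N\le(r|X|+1)^D$ pairs $(S,z)$. Put $\zeta=\delta\alpha^D/N$. The algorithm is as follows.

\begin{enumerate}
\item Cover $[0,1]^{kN}$ by $\lceil1/\zeta\rceil^{kN}$ rational boxes of side at most $\zeta$. For each box, use linear programming to find a strategy whose profile lies in the box, if one exists.
\item Do the same for Bob.
\item List the output distribution of every pair of strategies found.
\end{enumerate}

Each linear program has size $\exp(O(r))$, and $N=(k/\eps)^{O(\log(k/\eps))}$. This gives the stated running time.

For correctness, suppose that the profiles of $f$ and $f'$ lie in the same box, and put $u=f_c-f'_c$. Then
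\[
\|u^{\le D}\|_2^2\le\sum_{|S|\le D}\big\|\E[u\mid x_S]\big\|_2^2\le\frac{N\zeta^2}{\alpha^D}\le\delta^2 .
\]
By Fact~\ref{fact:levels}, replacing $f$ by $f'$ changes each of the $k^2$ output probabilities by at most $\delta+\rho^{D+1}\le2\delta$. The same holds for Bob. So every distribution simulable from $r$ copies is within total variation distance $2k^2\delta=\eps/2$ of a listed one. By the choice of $r$, every simulable distribution is within distance $\eps$ of a listed one. \qed

\appendix

\section{Definitions and Background}\label{sec:background}

\subsection{Facts about registers.}

In any register, $\|A\|_p$ is nondecreasing in $p$. H\"older's inequality states that $|\tr(A_1\cdots A_\ell)|\le\prod_j\|A_j\|_{p_j}$ whenever $\sum_j1/p_j=1$, where $p_j=\infty$ is allowed. For Hermitian $q$, the maximum of $\tr(Fq)$ over Hermitian $F$ with $\|F\|_\infty\le1$ equals $\|q\|_1$, and it is attained at $F=\mathrm{sign}(q)$. Every source satisfies $|\psi(A\otimes B)|\le\|A\|_2\|B\|_2$ for Hermitian $A,B$, by Cauchy--Schwarz.

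\begin{fact}\label{fact:levels}
A Hermitian element of a product of $n$ registers has an orthogonal decomposition $A=\sum_{S\subseteq[n]}A_S$. Here $A_S$ lies in the tensor product of the trace-zero subspaces at the sites of $S$ and the multiples of $1$ at the other sites.

If $\Psi$ is a product of $n$ sources, then $\Psi(A_S\otimes B_{S'})=0$ for $S\ne S'$. On the block indexed by $S$, the form $\Psi$ is the tensor product of the forms on trace-zero elements at the sites of $S$. Consequently, if every factor has maximal correlation at most $\rho$, then so does $\Psi$, and
\[
\big|\Psi(A\otimes B)-\Psi(A^{\le D}\otimes B^{\le D})\big|\le\rho^{D+1}\|A\|_2\|B\|_2 .
\]
\end{fact}

\begin{proof}
At each site, split the Hermitian elements into multiples of $1$ and elements of trace zero. The form of a source is block diagonal for this splitting, because its marginals are the traces. Take tensor products. The block indexed by $S$ then has norm at most $\rho^{|S|}$.
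\end{proof}

\begin{fact}[Duhamel's formula]\label{fact:duhamel}
Let $R,\Delta$ be Hermitian, let $t>0$, and put $U_v(y)=\exp\big(\sqrt{-1}\,ty(R+v\Delta)\big)$. Then
\[
\frac{d^j}{dv^j}\tr U_v(1)=(\sqrt{-1}\,t)^j\;\E\,\tr\big(U_v(y_0)\,\Delta\,U_v(y_1)\cdots\Delta\,U_v(y_j)\big),
\]
where $(y_0,\dots,y_j)$ is uniform on the probability simplex. Each $U_v(y)$ is unitary, so for $j\ge1$ the absolute value is at most $t^j\|\Delta\|_j^j$.
\end{fact}

\subsection{Facts about convexity and sampling.}

\begin{fact}\label{fact:distance}
The distance from a point $v$ to a nonempty compact convex set $\mathcal K$ in a Euclidean space equals
\[
\max_{\|q\|_2\le1}\Big(\langle v,q\rangle-\max_{F\in\mathcal K}\langle F,q\rangle\Big).
\]
\end{fact}

\begin{fact}\label{fact:empirical}
Let $\widehat P$ be the empirical distribution of $r$ independent samples from a distribution $P$ with support size $w$. Then
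\[
\E\|\widehat P-P\|_1\le\sum_z\sqrt{P(z)/r}\le\sqrt{w/r}.
\]
\end{fact}

\end{document}
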